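\documentclass[12pt]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}

\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\Rn{{{\mathbb R}^n}}
\def\p#1{{\left({#1}\right)}}
\def\n#1{{\left\|{#1}\right\|}}
\def\jp#1{{\left\langle{#1}\right\rangle}}
\def\supp{\operatorname{supp}}
\def\dist{\operatorname{dist}}
\def\va{\varphi}
\def\ka{\kappa}
\def\tq{\widetilde q}
\def\tr{\widetilde r}

\title[Inhomogeneous Strichartz estimates]
{The range of spatial exponents in inhomogeneous Strichartz estimates
via canonical transforms and comparison}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The paper studies inhomogeneous Strichartz estimates for the
Schr\"odinger equation in the gap between the sufficient and the
necessary conditions of Foschi and Vilela. In dimensions $n\geq5$, the
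set of spatial exponents for which such an estimate holds is determined
up to its boundary. It is a pentagon lying strictly between the two known
ones. In every dimension $n\geq3$, estimates outside the range of Foschi
and Vilela are obtained, and their necessary conditions are shown not to
be sufficient. For this purpose, a Strichartz norm is compared with
smoothing norms along lines, and these are reduced by canonical
transforms to a one dimensional model. The sharpness is shown by a point
source which moves with three different velocities on three time scales.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Space-time integrability of solutions to the Schr\"odinger equation has
been studied continuously since the work of Strichartz \cite{St}. For the
homogeneous equation in dimensions $n\geq3$, the list of mixed norm
estimates with $L^2$ data was completed by Keel and Tao \cite{KT}. The
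inhomogeneous equation satisfies further estimates, as was observed by
Cazenave and Weissler \cite{CW} and by Kato \cite{Ka}. They are useful in
nonlinear problems because they often make it unnecessary to
differentiate the nonlinearity. The determination of their range is a
long-standing open problem.

Throughout the paper we assume $n\geq3$. The estimate in question is
\begin{equation}\label{EQ:main}
\n{\int_{-\infty}^t e^{i(t-s)\Delta}F(s)\,ds}_{L^q(\R_t,L^r(\R^n_x))}
\leq C\n{F}_{L^{\tq'}(\R_t,L^{\tr'}(\R^n_x))},
\end{equation}
where $1\leq q,r,\tq,\tr\leq\infty$. By duality the pairs $(q,r)$ and
$(\tq,\tr)$ can be exchanged, so let us suppose $r\leq\tr$. We will use
the coordinates
\begin{equation}\label{EQ:coord}
\alpha=\frac12-\frac1r,\qquad \ka=\frac{n-2}{r}-\frac{n}{\tr}.
\end{equation}
Scaling and translation invariance require
\begin{equation}\tag{{\bf S}}
\frac1q+\frac1{\tq}=\beta\leq1,\qquad
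\beta=\frac n2\p{1-\frac1r-\frac1{\tr}}=\frac12+(n-1)\alpha+\frac\ka2 .
\end{equation}
Foschi \cite{F} and Vilela \cite{V} independently studied the remaining
restrictions, and their results include the following:
\begin{itemize}
\item[(1)] if $\ka<0$, then \eqref{EQ:main} holds under (S), provided
that $\beta<1$ and $0<1/q<n\alpha$;
\item[(2)] the conditions $1/q\leq n\alpha$, $\ka\leq2\alpha$ and
$\ka\leq2/q$ are necessary.
\end{itemize}
Here $\ka\leq2\alpha$ is the familiar condition $1/r-1/\tr\leq1/n$. Thus
the set of points $(1/r,1/\tr)$ for which \eqref{EQ:main} holds with some
$q,\tq$ lies between two pentagons, with sides on $\ka=0$ and on
$\ka=2\alpha$ respectively. Subsequent papers by Koh \cite{Ko}, Koh and
Seo \cite{KS}, and Bez, Cunanan and Lee \cite{BCL} treated, among other
things, boundary cases and weak type substitutes in the smaller pentagon.
Wider ranges are available after spherical averaging, see Schippa
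\cite{Sc}. To our knowledge, however, estimate \eqref{EQ:main} has not
been proved for any pair $(r,\tr)$ with $\ka>0$, nor has any pair in the
interior of the larger pentagon been excluded.

Our aim is to show that neither pentagon is the right one, and to find
the right one for $n\geq5$. Its side is given by
\begin{equation}\label{EQ:answer}
\ka=\frac32\,\alpha,\qquad\text{that is,}\qquad
\frac{2n-1}{2r}-\frac n{\tr}=\frac34
\end{equation}
(Theorem \ref{Th:range}). More precisely, we will prove for all $n\geq3$
that \eqref{EQ:main} implies
\begin{equation}\tag{{\bf C}}
\frac1{\tq}-\frac1r\geq\ka,\qquad
\frac1{\tq}-\frac1r\geq2\ka-\alpha,\qquad
\ka\leq\frac32\,\alpha .
\end{equation}
If $n\geq5$, $\ka>0$ and $q\leq r$, then (S) and (C) with strict
inequalities are also sufficient (Corollary \ref{Cor:four}). Lower
dimensions are improved from both sides. For example, let $n=r=3$.
Then (1) gives estimates for $\tr<9$, and (2) excludes no finite
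$\tr\geq3$. We obtain estimates for $\tr<15$, and show that there are none
for $\tr>36$.

Our argument resembles in part the approach to smoothing estimates due to
Ruzhansky and Sugimoto \cite{RS}. That approach consists of two steps. A
{\it canonical transform} brings the problem exactly to a normal form in
low dimension. A {\it comparison principle}, obtained from a change of
variables and Plancherel's theorem, relates the solution to a travelling
wave, and the gain appears as a Jacobian. In \cite{RS} the inner norm is
always of $L^2$ type, and estimate \eqref{EQ:main} is not considered. We
do not quote theorems from there, and proceed as follows.

The mass of $u=e^{it\Delta}\va$, averaged over unit distances, is an exact
superposition of travelling waves. Its squared $L^2$--norm $Q$ is therefore
an integral over lines $\gamma$ of the smoothing norms
\[
\iint_{|x-\gamma(t)|\lesssim1}|u(t,x)|^2\,dxdt .
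\]
We will show that $Q$ and $\n{\va}_{L^2}$ control the norm of $u$ in
$L^{2(n+4)/(n+2)}$, locally in time. Now let $u$ be produced by a source
$F$. Then the smoothing norm is a quadratic form in $F$. A Galilean
transform moves any two source points to the time axis, and a fractional
linear change of time turns the kernel of this form into a one dimensional
integral with phase $a\tau+b/\tau$. The number $3/2$ in
\eqref{EQ:answer} comes from the decay of this integral. The same model
suggests the counterexample.

Three questions are not settled here. We do not treat the boundary of the
range. We do not find the exact range for $n=3,4$. And for $\ka>0$ we do
not find the largest possible $q$.

The paper is arranged as follows. Section \ref{SECTION:comparison}
contains the comparison principle. In Section \ref{SECTION:canonical} we
carry out the reduction to the one dimensional model, and in Section
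\ref{SECTION:smoothing} we use it to estimate $Q$. Section
\ref{SECTION:main} contains the main results, and Section
\ref{SECTION:sharp} the counterexample.

As for the notation, we write $U(t)=e^{it\Delta}$, $J=[2,4]$ and
$\jp{x}=(1+|x|^2)^{1/2}$. The kernel of $U(t)$ is
$E_t(x)=(4\pi it)^{-n/2}e^{i|x|^2/4t}$, and the Fourier transform is
unitary. Positive constants $C,c$ may change from line to line. They
depend only on $n$, on the exponents, and on a small parameter $\eta>0$
when it is present.

\section{Comparison principle}\label{SECTION:comparison}

By a {\it line} we mean a map $\gamma(t)=y+2t\xi$, which we identify with
$(y,\xi)\in\R^{2n}$. The corresponding Galilean transform
$I_\gamma f(x)=e^{ix\cdot\xi}f(x-y)$ satisfies
\begin{equation}\label{EQ:galilei}
U(t)I_\gamma f(x)=e^{i(x\cdot\xi-t|\xi|^2)}(U(t)f)(x-\gamma(t)).
\end{equation}
Let $g(x)=\pi^{-n/4}e^{-|x|^2/2}$ and
\[
G_t(x)=|U(t)g(x)|^2=(\pi\nu)^{-n/2}e^{-|x|^2/\nu},\qquad \nu=1+4t^2.
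\]
For $\va\in L^2(\Rn)$ and $u(t)=U(t)\va$ we set
\[
H(t,\cdot)=G_t*|u(t)|^2,\qquad
N(\gamma)=\int_JH(t,\gamma(t))\,dt,\qquad
Q(\va)=\int_J\int_\Rn H^2\,dxdt.
\]
Thus $N(\gamma)$ is the square of a smoothing norm whose weight moves
along $\gamma$. Note that $Q(I_\gamma\va)=Q(\va)\leq C\n{\va}_{L^2}^4$. We
also use the Husimi measure
\[
d\mu(\gamma)=(2\pi)^{-n}|(\va,I_\gamma g)|^2\,dyd\xi .
\]
The following classical identity compares $u$ with travelling waves.

\begin{thm}\label{Th:travel}
For every $t\in\R$ and every Borel function $w\geq0$ on $\Rn$ we have
\begin{equation}\label{EQ:travel}
\int w(\gamma(t))\,d\mu=\int w(x)H(t,x)\,dx,\qquad
\int w(\xi)\,d\mu=\int w\,(G_0*|\widehat\va|^2)\,d\xi .
\end{equation}
Consequently, $\mu$ has total mass $\n{\va}_{L^2}^2$, and
\begin{equation}\label{EQ:QN}
Q(\va)=\int N(\gamma)\,d\mu(\gamma).
\end{equation}
\end{thm}

\begin{proof}
By unitarity and \eqref{EQ:galilei},
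\[
|(\va,I_\gamma g)|
=\Big|\int e^{-ix\cdot\xi}u(t,x)\overline{(U(t)g)(x-\gamma(t))}\,dx\Big|.
\]
We change variables from $(y,\xi)$ to $(\gamma(t),\xi)$ and apply
Plancherel's theorem in $\xi$. This gives the first identity, and
Plancherel's theorem in $y$ gives the second. Taking $w=H(t,\cdot)$ and
integrating over $J$, we get \eqref{EQ:QN}.
\end{proof}

We can now compare a Strichartz type norm with $Q$. Let
\[
r_0=\frac{2(n+4)}{n+2},\qquad p=\frac{2(n+2)}n .
\]

\begin{thm}\label{Th:comp}
Suppose $0<\theta<2/(n+2)$. Then for all $\va\in L^2(\Rn)$ we have
\begin{equation}\label{EQ:comp}
\n{U(t)\va}_{L^{r_0}(J\times\Rn)}^{r_0}
\leq C\,Q(\va)^\theta\n{\va}_{L^2}^{r_0-4\theta}.
\end{equation}
\end{thm}

The proof combines refined decoupling with an $L^2$ bound on the set where
many wave packets overlap. This scheme is familiar in restriction theory,
see Wang and Wu \cite{WW}, and Carbery, Iliopoulou and Wang \cite{CIW} for
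closely related weighted estimates. It matters for us that
\eqref{EQ:comp} has no restriction on the frequencies.

We quote two results. Fix a Schwartz function $\psi$ with
$\supp\widehat\psi\subset[-1,1]^n$ and
$\sum_{k\in\Z^n}|\widehat\psi(\xi-k)|^2=(2\pi)^{-n}$. Then the functions
$\psi_{y,k}(x)=e^{ix\cdot k}\psi(x-y)$, $y,k\in\Z^n$, form a Parseval
frame in $L^2(\Rn)$. For $t\in J$, the wave packet $U(t)\psi_{y,k}(x)$
decays rapidly in $|x-y-2tk|$.

\begin{lem}[\cite{GIOW}, Theorem 4.2]\label{Lem:GIOW}
Let $\eta>0$, $R\geq2$ and $M\geq1$. Let $\mathcal W$ be a finite set of
pairs $(y,k)$ with $k\in[-2R,2R]^n$, and let $1\leq|c_{y,k}|\leq2$. Assume
that each point $(t,x)$ of a measurable set $Y\subset J\times\Rn$
satisfies $|x-y-2tk|\leq R^\eta$ for at most $M$ pairs in $\mathcal W$.
Then
\[
\int_Y\Big|\sum_{\mathcal W}c_{y,k}U(t)\psi_{y,k}\Big|^p\,dxdt
\leq CR^\eta M^{2/n}\,\#\mathcal W .
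\]
\end{lem}

This is the refinement, by Guth, Iosevich, Ou and Wang and independently
by Du and Zhang, of the decoupling theorem of Bourgain and Demeter
\cite{BD}. It is usually written in the variables $(R^2t,Rx)$, on a ball
of radius $R^2$. We have summed over such balls, each wave packet being
essentially supported in boundedly many of them.

\begin{lem}[Tao \cite{T}]\label{Lem:Tao}
Suppose $a>(n+3)/(n+1)$. Let $\widehat f_1,\widehat f_2$ be supported in
cubes of side $\rho$ whose distance is comparable to $\rho$. Then
\[
\n{U(t)f_1\cdot U(t)f_2}_{L^a(\R^{1+n})}
\leq C\rho^{n-(n+2)/a}\n{f_1}_{L^2}\n{f_2}_{L^2}.
\]
\end{lem}

\begin{proof}[Proof of Theorem \ref{Th:comp}]
Let $\n{\va}_{L^2}=1$, $R\geq2$, and let $\eta>0$ be small. All space-time
integrals are taken over $J\times\Rn$.

{\it Step 1.} Assume that $\widehat\va$ is supported in a cube of side
$2R$. We claim that
\begin{equation}\label{EQ:step1}
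\iint|u|^{r_0}\leq CR^{(n+3)\eta}Q(\va)^{2/(n+2)}+CR^{-1}.
\end{equation}
By \eqref{EQ:galilei} we may take the cube to be $[-R,R]^n$. Write
$\va=\sum c_{y,k}\psi_{y,k}$ with
$c_{y,k}=(\va,\psi_{y,k})=(u(t),U(t)\psi_{y,k})$, and set
\[
m(t,x)=\int_{|x'-x|\leq2R^\eta}|u(t,x')|^2\,dx' .
\]
We apply Bessel's inequality to the restriction of $u(t)$ to this ball,
and the decay of the wave packets to the rest of $u(t)$. This yields
\begin{equation}\label{EQ:bessel}
\sum_{|x-y-2tk|\leq R^\eta}|c_{y,k}|^2\leq2m(t,x)+CR^{-n-2}.
\end{equation}
Let us deduce that
\begin{equation}\label{EQ:levelp}
\iint_{m\leq h}|u|^p\leq CR^{2\eta}h^{2/n}\qquad(h\geq R^{-n-2}).
\end{equation}
Divide the coefficients with $|c_{y,k}|\geq R^{-2n}$ into $O(\log R)$
groups $\sigma\leq|c_{y,k}|<2\sigma$. A group has at most $\sigma^{-2}$
members. By \eqref{EQ:bessel}, at most $M=Ch\sigma^{-2}$ of them pass
within distance $R^\eta$ of a point where $m\leq h$. If $M\geq1$, Lemma
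\ref{Lem:GIOW} bounds the integral for this group by
\[
C\sigma^pR^\eta(h\sigma^{-2})^{2/n}\sigma^{-2}=CR^\eta h^{2/n}.
\]
If $M<1$, the sum over the group is $O(R^{-n})$ on $\{m\leq h\}$. The same
is true of the sum over $|c_{y,k}|<R^{-2n}$. Since every partial sum has
$L^2_x$--norm at most one, these contribute $O(R^{-4})\leq Ch^{2/n}$.
The triangle inequality gives \eqref{EQ:levelp}.

On the other hand, the mass of $u(t)$ in a unit cube is at most $CH(t,x)$
for all $x$ in that cube. Hence $\iint|u|^2m\leq CR^{n\eta}Q(\va)$ by the
Cauchy--Schwarz inequality, and so
\begin{equation}\label{EQ:level2}
\iint_{m>h/2}|u|^2\leq CR^{n\eta}h^{-1}Q(\va).
\end{equation}
Note that $r_0=\frac2{n+2}\cdot2+\frac n{n+2}\cdot p$. On each of the
$O(\log R)$ sets $\{h/2<m\leq h\}$ with dyadic $R^{-n-2}\leq h\leq1$, we
apply H\"older's inequality to \eqref{EQ:levelp} and \eqref{EQ:level2},
and the powers of $h$ cancel. On $\{m\leq R^{-n-2}\}$ we use
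\eqref{EQ:levelp} and $\iint|u|^2=2$. This proves \eqref{EQ:step1}.

{\it Step 2.} By density we may assume that $\widehat\va$ has compact
support, of arbitrary size. Take $\chi\in C_0^\infty((-1,1)^n)$ with
$\sum_{k\in\Z^n}\chi(\cdot-k)=1$, and set $\va_k=\chi(D_x/R-k)\va$ and
$u_k=U(t)\va_k$. Up to a constant, the numbers $u_k(t,x)$ are the Fourier
coefficients of the periodisation of $z\mapsto\check\chi(z)u(t,x-z/R)$.
Therefore
\[
\sum_k|u_k(t,x)|^2\leq C\int\jp{z}^{-n-1}|u(t,x-z/R)|^2\,dz.
\]
Convolving with $G_t$ and taking $L^2$--norms, we obtain
$\sum_kQ(\va_k)\leq CQ(\va)$. Also $\sum_k\n{\va_k}_{L^2}^2\leq C$. By
\eqref{EQ:step1}, homogeneity and H\"older's inequality,
\begin{equation}\label{EQ:diag}
\begin{aligned}
\sum_k\iint|u_k|^{r_0}
&\leq CR^{(n+3)\eta}\sum_kQ(\va_k)^{\frac2{n+2}}
\n{\va_k}_{L^2}^{\frac{2n}{n+2}}+CR^{-1}\\
&\leq CR^{(n+3)\eta}Q(\va)^{\frac2{n+2}}+CR^{-1}.
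\end{aligned}
\end{equation}

To add up the pieces we follow Tao, Vargas and Vega \cite{TVV}. Let $v$ be
the sum of $u_k$ over one class of $k$ modulo $2\Z^n$. The cubes
$R(k+[-1,1)^n)$ of this class tile $\Rn$. We take them as the smallest
cubes of a translated and dilated standard dyadic grid, and write
$v_\Theta$ for the part of $v$ with frequencies in $\Theta$. Then
\[
v^2=\sum_{\text{near}}v_\Theta v_{\Theta'}
+\sum_{j\geq1}\ \sum_{\Theta\sim_j\Theta'}v_\Theta v_{\Theta'} .
\]
The first sum is over equal or adjacent smallest cubes, and
$\Theta\sim_j\Theta'$ means that the cubes have side $2^jR$ and are not
adjacent, but have adjacent parents. In the first sum, and in the inner
sum for each $j$, the doubles of the cubes $\Theta+\Theta'$ have bounded
overlap. Interpolation between $L^1$ and $L^2$ (\cite[Lemma 6.1]{TVV})
gives, for each of these sums,
\[
\iint\Big|\sum v_\Theta v_{\Theta'}\Big|^{r_0/2}
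\leq C\sum\iint|v_\Theta v_{\Theta'}|^{r_0/2}.
\]
For the first sum this is bounded by \eqref{EQ:diag}. For the others, take
$(n+3)/(n+1)<a<(n+2)/n$ in Lemma \ref{Lem:Tao}, so that the power of
$\rho$ is negative. Since $1<r_0/2<a$, H\"older's inequality and the
trivial bound in $L^1(J\times\Rn)$ give
\[
\n{v_\Theta v_{\Theta'}}_{L^{r_0/2}}
\leq C(2^jR)^{-c}\n{v_\Theta(0)}_{L^2}\n{v_{\Theta'}(0)}_{L^2}.
\]
Summing over the cubes, over $j$, and over the $2^n$ classes, we arrive at
\[
\iint|u|^{r_0}\leq CR^{(n+3)\eta}Q(\va)^{2/(n+2)}+CR^{-c},
\]
where $c>0$ depends only on $n$. We finally choose
$R=2+Q(\va)^{-1/c}$ and take $\eta$ small enough.
\end{proof}

\section{Canonical transforms and the model estimate}
\label{SECTION:canonical}

From now on we consider data of the form
\[
\va=\va_F=\int_0^1U(-s)F(s)\,ds,
\]
where $F$ is supported in $[0,1]\times\Rn$. For $t\in J$, the function
$u=U(t)\va_F$ is the integral in \eqref{EQ:main}. By the endpoint estimate
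of Keel and Tao \cite{KT},
\begin{equation}\label{EQ:KT}
\n{\va_F}_{L^2}\leq C\n{F}_{L^2(\R_t,L^{2n/(n+2)}(\R^n_x))}.
\end{equation}
If $F$ is bounded and integrable, we have
\begin{equation}\label{EQ:form}
N(\gamma)=\iint F(s,y)\overline{F(s',y')}\,
\mathcal K(\gamma;s,y,s',y')\,dsdy\,ds'dy',
\end{equation}
where
\[
\mathcal K=\int_J\int_\Rn G_t(x-\gamma(t))\,
E_{t-s}(x-y)\overline{E_{t-s'}(x-y')}\,dxdt .
\]

\begin{thm}\label{Th:model}
Let $s,s'\in[0,1]$ and $\delta=|s-s'|>0$. Let $\ell$ be the line with
$\ell(s)=y$ and $\ell(s')=y'$, and let $z=\gamma-\ell$. Then we have
\begin{align}
|\mathcal K|&\leq C\int_J\jp{\delta z(t)}^{-n}\,dt,\label{model:1}\\
|\mathcal K|&\leq C\delta^{-1/2}\jp{z(s)}^{-1}
\sup_{t\in J}\jp{\delta z(t)}^{-n-1}.\label{model:2}
\end{align}
\end{thm}

\begin{proof}
We first move $\ell$ to the time axis by substituting $x=\ell(t)+x'$. Then
\[
\frac{|x-y|^2}{4(t-s)}-\frac{|x-y'|^2}{4(t-s')}
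=A(t)|x'|^2+\frac{s'-s}4|\dot\ell|^2,\qquad
A(t)=\frac{s-s'}{4(t-s)(t-s')}.
\]
The integral in $x'$ is Gaussian:
\[
\int G_t(x'-z)e^{iA|x'|^2}dx'
=(1-iA\nu)^{-n/2}\exp\p{iA|z|^2-\frac{A^2\nu}{1-iA\nu}|z|^2}.
\]
Since $1\leq t-s,\,t-s'\leq4$, it follows that
\begin{equation}\label{EQ:onedim}
\mathcal K=\int_Je^{iA(t)|z(t)|^2}a(t)\,dt,\qquad
a(t)=a_0(t)e^{-b(t)\delta^2|z(t)|^2},
\end{equation}
where $a_0$ and $b$ are uniformly bounded in $C^1(J)$ and
$\operatorname{Re}b\geq c$. This implies \eqref{model:1}, and also
\eqref{model:2} when $|z(s)|\leq1$. Moreover,
$|a'|\leq C(1+\delta|\dot z|)e^{-c\delta^2|z|^2}$, and
$\int_\R\delta|\dot z|e^{-c\delta^2|z(t)|^2}dt\leq C$ because $z$ is
affine. Hence
\begin{equation}\label{EQ:variation}
\sup_J|a|+\int_J|a'|\,dt\leq C\sup_{t\in J}\jp{\delta z(t)}^{-n-1}.
\end{equation}

Next we introduce the new time $\tau=(t-s)/(t-s')\in[1/4,4]$. Up to
additive constants, the phase in \eqref{EQ:onedim} equals
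\[
\frac{|z(s)|^2}{4(t-s)}-\frac{|z(s')|^2}{4(t-s')},
\qquad\text{and hence}\qquad
\frac{|z(s)|^2\tau^{-1}+|z(s')|^2\tau}{4(s-s')}.
\]
The second derivative of this normal form in $\tau$ is at least
$c|z(s)|^2/\delta$ in modulus, and the Jacobian is
$|dt/d\tau|=(t-s')^2/\delta$. By van der Corput's lemma, $|\mathcal K|$ is
at most $C\delta^{-1}\cdot\delta^{1/2}|z(s)|^{-1}$ times the left hand side
of \eqref{EQ:variation}. This proves \eqref{model:2} when $|z(s)|\geq1$.
\end{proof}

\section{Smoothing estimates for inhomogeneous equations}
\label{SECTION:smoothing}

Let $\lambda>0$ and let $T\subset[0,1]$ be measurable. We consider sources
which satisfy
\begin{equation}\tag{{\bf A}}
|F|\leq\lambda^n,\qquad
|\{y:F(s,y)\neq0\}|\leq\lambda^{-n},\qquad
F(s,\cdot)=0\quad(s\notin T).
\end{equation}
Nothing is assumed about the shape of the support or about the phase of
$F$. Note that $\n{F(s)}_{L^1}\leq1$, and that \eqref{EQ:KT} gives
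\begin{equation}\label{EQ:mass}
\n{\va_F}_{L^2}^2\leq C|T|\lambda^{n-2}.
\end{equation}

\begin{thm}\label{Th:Q}
Assume {\rm(A)} with $\lambda\geq1$. Then we have
\begin{align}
Q(\va_F)&\leq C|T|^2\lambda^{n-3}\log(2\lambda)&&(n\geq3),\label{Q:1}\\
Q(\va_F)&\leq C|T|\,\lambda^{n-7/2}\log(2\lambda)&&(n\geq4).\label{Q:2}
\end{align}
\end{thm}

We need to know how many lines can stay near a given one.

\begin{lem}\label{Lem:lines}
Assume {\rm(A)}. Let $\ell$ be a line, $z=\gamma-\ell$, and $L,\rho\geq1$.
Then
\begin{equation}\label{lines:1}
\mu\{\gamma:|z(t)|\leq L\}\leq C|T|\min(L,\lambda)^{n-2}\qquad(t\in J).
\end{equation}
If $n\geq4$, we also have
\begin{equation}\label{lines:2}
\mu\{\gamma:|z(t)|\leq L,\ |\dot z|\leq\rho\}
\leq CL\min(\rho,\lambda)^{n-3}\qquad(0\leq t\leq1).
\end{equation}
\end{lem}

\begin{proof}
Let $0\leq t\leq4$, and suppose first that $\dist(t,T)\geq d>0$. By
\eqref{EQ:travel},
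\[
\mu\{|z(t)|\leq L\}\leq C\int e^{-|x-\ell(t)|^2/L_1^2}|u(t,x)|^2\,dx,
\qquad L_1^2=L^2+\nu\leq CL^2.
\]
We expand $|u|^2$ as in \eqref{EQ:form}. The modulus of the resulting
Gaussian integral in $x$ is at most
\[
C|(t-s)(t-s')|^{-n/2}\,|L_1^{-2}-iA(t)|^{-n/2}
\leq C\p{d^2L^{-2}+|s-s'|}^{-n/2}.
\]
Since $n\geq3$, integration over $s,s'\in T$ gives
$\mu\{|z(t)|\leq L\}\leq C|T|(L/d)^{n-2}$. The same computation with the
second identity in \eqref{EQ:travel} leads to the kernel
$C(\rho^{-2}+|s-s'|)^{-n/2}$, and gives
$\mu\{|\dot z|\leq\rho\}\leq C|T|\rho^{n-2}$. The total mass of $\mu$ is
bounded by \eqref{EQ:mass}. For $t\in J$ we can take $d=1$, and
\eqref{lines:1} follows.

For $0\leq t\leq1$, we split $F$ into the pieces $d<|s-t|\leq2d$ with
dyadic $d$. The square root of the $\mu$--measure of a fixed set is a
seminorm in $\va$. With $\rho_*=\min(\rho,\lambda)$, the three bounds above
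show that the square root of the left hand side of \eqref{lines:2} is at
most
\[
C\sum_dd^{1/2}\min(\rho_*,L/d)^{(n-2)/2}
\leq C(L/\rho_*)^{1/2}\rho_*^{(n-2)/2},
\]
where we have used $n\geq4$ to sum over $d\geq L/\rho_*$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Th:Q}]
By \eqref{EQ:QN} and \eqref{EQ:form},
\begin{equation}\label{EQ:Qsup}
Q(\va_F)\leq\int_T\int_T\ \sup_{y,y'}\int|\mathcal K|\,d\mu(\gamma)\ dsds'.
\end{equation}
We use the notation of Theorem \ref{Th:model} and put
$\rho_\delta=\min(1/\delta,\lambda)$. Summing \eqref{lines:1} over
$L=2^j/\delta$, $j\geq0$, we get
\begin{equation}\label{EQ:thick}
\int\int_J\jp{\delta z(t)}^{-n}\,dt\,d\mu\leq C|T|\rho_\delta^{n-2}.
\end{equation}
Thus \eqref{model:1} gives
$Q(\va_F)\leq C|T|^2\int_0^1\rho_\delta^{n-2}d\delta$, which implies
\eqref{Q:1}.

Now let $n\geq4$. We claim that
\begin{equation}\label{EQ:claim}
\int|\mathcal K|\,d\mu\leq C\delta^{-1/2}\rho_\delta^{n-3}\log(2/\delta).
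\end{equation}
Let $t_0$ be a point where $|z|$ attains its minimum on $J$. Since
$t_0-s\geq1$, we have
\begin{equation}\label{EQ:speed}
|\dot z|\leq|z(s)|+|z(t_0)|.
\end{equation}
There are two kinds of lines.

(i) Suppose $|z(s)|\geq1/\delta$. On a subinterval of $J$ of length
$(1+\delta|\dot z|)^{-1}$ we have $\delta|z(t)|\leq\delta|z(t_0)|+1$. By
\eqref{EQ:speed},
$1+\delta|\dot z|\leq C\delta|z(s)|\jp{\delta z(t_0)}$. Hence
\[
\int_J\jp{\delta z(t)}^{-n}dt
\geq c\,\delta^{-1}|z(s)|^{-1}\jp{\delta z(t_0)}^{-n-1},
\]
and \eqref{model:2} yields
$|\mathcal K|\leq C\delta^{1/2}\int_J\jp{\delta z(t)}^{-n}dt$. By
\eqref{EQ:thick}, these lines contribute at most
$C\delta^{1/2}\rho_\delta^{n-2}\leq C\delta^{-1/2}\rho_\delta^{n-3}$.

(ii) Suppose $|z(s)|<1/\delta$. Then \eqref{model:2} and \eqref{EQ:speed}
yield
\[
|\mathcal K|\leq C\delta^{-1/2}\jp{z(s)}^{-1}\jp{\delta\dot z}^{-n-1}.
\]
We apply \eqref{lines:2} at time $s$, with dyadic $1\leq L\leq2/\delta$ and
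with $\rho=2^j/\delta$. These lines contribute at most
\[
C\delta^{-1/2}\sum_L\sum_{j\geq0}L^{-1}2^{-(n+1)j}\,
L\,(2^j\rho_\delta)^{n-3}
\leq C\delta^{-1/2}\rho_\delta^{n-3}\log(2/\delta).
\]

This proves \eqref{EQ:claim}. Inserting it in \eqref{EQ:Qsup}, we obtain
\[
Q(\va_F)\leq C|T|\int_0^1\delta^{-1/2}\rho_\delta^{n-3}\log(2/\delta)\,d\delta
\leq C|T|\lambda^{n-7/2}\log(2\lambda).\qedhere
\]
\end{proof}

\section{Strichartz estimates for inhomogeneous equations}
\label{SECTION:main}

We now state the main results. Recall the notation \eqref{EQ:coord}, and
that $\ka>0$ describes the region outside the range of \cite{F,V}.

\begin{thm}\label{Th:suff}
Suppose $n\geq3$, $1<q,r,\tq,\tr<\infty$ and $\ka>0$. If $n=3$, suppose
also $\ka<\alpha$. Assume {\rm(S)} with $\beta<1$, assume {\rm(C)} with
strict inequalities, and assume
\begin{equation}\label{EQ:qcond}
\min\p{\frac1q,\frac1r}>\frac{n+2}2\min(\ka,\alpha).
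\end{equation}
Then we have estimate \eqref{EQ:main}.
\end{thm}

For example, for $n=3$ the operator in \eqref{EQ:main} maps
$L^2_tL^{12/11}_x$ to $L^{8/3}_tL^3_x$. In general, if $0<\ka<\alpha$, the
lower bounds required of $1/q$ and $1/\tq$ have a sum less than $\beta$
precisely when $(n+3)\ka<2n\alpha$, which is true. So in every dimension
$n\geq3$ we obtain estimates for all $(r,\tr)$ such that
\[
0<\ka<\min\p{\alpha,\frac2{(n+2)r}},\qquad\beta<1 .
\]
In higher dimensions Theorem \ref{Th:suff} meets the necessary conditions.

\begin{thm}\label{Th:range}
Suppose $n\geq5$. Let $\mathcal P$ be the pentagon of points $(1/r,1/\tr)$
such that $r,\tr\geq2$ and
\[
\frac1r+\frac1{\tr}\geq1-\frac2n,\qquad
\frac{2n-1}{2r}-\frac n{\tr}\leq\frac34,\qquad
\frac{2n-1}{2\tr}-\frac nr\leq\frac34 .
\]
If $(1/r,1/\tr)$ is an interior point of $\mathcal P$, then estimate
\eqref{EQ:main} holds for some $q,\tq$. If $(1/r,1/\tr)\notin\mathcal P$,
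then it fails for all $q,\tq$.
\end{thm}

The vertices of $\mathcal P$ are
\begin{equation}\label{EQ:vertices}
\p{\frac12,\frac12},\qquad\p{\frac12,\frac{n-2}{2n}},\qquad
\p{\frac{4n-5}{2(4n-1)},\frac{4n^2-13n+4}{2n(4n-1)}},
\end{equation}
and their reflections in the diagonal. The last one has
$\alpha=2/(4n-1)$. The corresponding vertices of the sufficient and the
necessary pentagons of \cite{F,V} have $\alpha=2/(4n-4)$ and
$\alpha=2/(4n)$.

We can also describe all four exponents when $q$ is not too large. This
includes the case where the solution is measured in $L^r(\R^{1+n})$.

\begin{cor}\label{Cor:four}
Suppose $n\geq5$, $1<q,r,\tq,\tr<\infty$ and $\ka>0$. Suppose also that
$q\leq r$ or $1/q>(n+2)\alpha/2$. Then {\rm(S)} and {\rm(C)} are necessary
for estimate \eqref{EQ:main}, and they are sufficient if their
inequalities are strict.
\end{cor}

As in \cite{KT,F,V}, we pass through the local estimate
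\begin{equation}\label{EQ:local}
\n{U(t)\va_F}_{L^q(J,L^r(\Rn))}\leq C\n{F}_{L^{\tq'}([0,1],L^{\tr'}(\Rn))}.
\end{equation}
Let $\mathcal E$ be the set of points $(1/q,1/r,1/\tq,1/\tr)\in[0,1]^4$ for
which it holds. This set is convex by interpolation, and it is preserved
when $1/q$ or $1/\tq$ is increased. By the dispersive estimate and by
\eqref{EQ:KT}, it contains
\[
O=(0,0,0,0),\qquad V_0=\p{0,\frac12,\frac12,\frac{n-2}{2n}}.
\]

\begin{lem}\label{Lem:local}
The closure of $\mathcal E$ contains the points
\begin{align*}
V_1&=\p{\frac1{r_0},\frac1{r_0},\frac12,\frac{n^2-6}{2n(n+4)}}&&(n\geq3),\\
V_2&=\p{\frac1{r_0},\frac1{r_0},\frac1{r_0'},\frac{n^2-7}{2n(n+4)}}&&(n\geq4).
\end{align*}
\end{lem}

\begin{proof}
Put $a_1=\frac{n^2-6}{2(n+4)}$, $a_2=\frac{n^2-7}{2(n+4)}$, $p_1=2$ and
$p_2=r_0$. Assume (A) with $\lambda\geq1$. We insert \eqref{EQ:mass} and
either \eqref{Q:1} or \eqref{Q:2} in \eqref{EQ:comp}. The power of $|T|$
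is then $r_0/2$ or $r_0/2-\theta>1$, respectively. As
$\theta\to2/(n+2)$, the power of $\lambda$ tends to $r_0a_1$ or $r_0a_2$.
Thus for every $\eta>0$ we have
\[
\n{U(t)\va_F}_{L^{r_0}(J\times\Rn)}\leq C\lambda^{a_i+\eta}|T|^{1/p_i}
\qquad(i=1,2).
\]
If $\lambda<1$, the $L^{r_0'}$--$L^{r_0}$ dispersive estimate bounds the
same norm by $C\lambda^{n/r_0}|T|$.

Now let $a_i<n/\tr<n/r_0$, and let $F$ be any function with
$\n{F(s)}_{L^{\tr'}}\leq1_T(s)$. For $\lambda\in2^\Z$, let $F_\lambda$ be
the restriction of $F$ to the set
$\lambda^{n/\tr'}\leq|F|<(2\lambda)^{n/\tr'}$. By Chebyshev's inequality,
$2^{-n}\lambda^{n/\tr}F_\lambda$ satisfies (A). Hence, for small $\eta$,
\[
\n{U(t)\va_F}_{L^{r_0}}\leq C|T|^{1/p_i}
\Big(\sum_{\lambda\geq1}\lambda^{a_i+\eta-n/\tr}
+\sum_{\lambda<1}\lambda^{n/r_0-n/\tr}\Big)\leq C|T|^{1/p_i}.
\]
Finally, let $\tq'>p_i$ and let $F$ have norm one in
$L^{\tq'}([0,1],L^{\tr'})$. We split $[0,1]$ into the set where
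$\n{F(s)}_{L^{\tr'}}\leq1$ and the sets where this norm lies in
$(2^{j},2^{j+1}]$, $j\geq0$. The latter have measure at most
$2^{-j\tq'}$, and summation gives \eqref{EQ:local} with $q=r=r_0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Th:suff}]
In the affine coordinates $(1/q,\alpha,1/\tq-1/r,\ka)$, our four points
are
\begin{gather*}
O=\p{0,\tfrac12,0,0},\qquad V_0=(0,0,0,0),\\
V_1=\tfrac1{n+4}\p{\tfrac{n+2}2,1,1,1},\qquad
V_2=\tfrac1{n+4}\p{\tfrac{n+2}2,1,2,\tfrac32}.
\end{gather*}
Let $\sigma=\min(\ka,\alpha)$, and give them the weights
\[
2(\alpha-\sigma),\quad\frac2r-(n+2)\sigma,\quad
(n+4)(3\sigma-2\ka),\quad2(n+4)(\ka-\sigma).
\]
These add up to one, and they are non-negative by (C) and
\eqref{EQ:qcond}. The last one vanishes if $n=3$. The resulting point is
$(\frac{n+2}2\sigma,\alpha,2\ka-\sigma,\ka)$, and
$2\ka-\sigma=\max(\ka,2\ka-\alpha)$. Increasing $1/q$ and $1/\tq$, we see
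that the closure of $\mathcal E$ contains every point which satisfies the
assumptions other than (S). These points form an open set and
$\mathcal E$ is convex, so they belong to $\mathcal E$.

The passage to \eqref{EQ:main} is the standard one. We decompose
$\{s<t\}$ into dyadic Whitney squares $I\times I'$ of side $2^j$, with
$\dist(I,I')\in\{2^j,2^{j+1}\}$. Let $B_j(F,G)$ be the integral of
$(U(t-s)F(s),G(t))$ over the squares of side $2^j$. Let $1/a=1/q\pm\eta$
with small $\eta$. We rescale \eqref{EQ:local} on each square, and sum over
the squares using $1/a+1/\tq\leq1$. By (S), this gives
\[
|B_j(F,G)|\leq C2^{\pm\eta j}\n{F}_{L^{\tq'}L^{\tr'}}\n{G}_{L^{a'}L^{r'}}.
\]
If $\n{F(s)}_{L^{\tr'}}\leq1_{T_1}(s)$ and
$\n{G(t)}_{L^{r'}}\leq1_{T_2}(t)$, it follows that
\[
\sum_j|B_j(F,G)|\leq C|T_1|^{1/\tq'}|T_2|^{1/q'}
\sum_j\min_\pm\p{2^j/|T_2|}^{\pm\eta}\leq C|T_1|^{1/\tq'}|T_2|^{1/q'}.
\]
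This restricted weak type estimate in time holds, with fixed $r,\tr$, on
an open segment of the line $1/q+1/\tq=\beta$. Since $\tq'<q$, real
interpolation gives \eqref{EQ:main}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{Cor:four} and Theorem \ref{Th:range}]
Conditions (S) and $r,\tr\geq2$ are known to be necessary, see (2) in the
introduction. Condition (C) is necessary by Theorem \ref{Th:nec} below.
Together with duality, this proves the negative statements.

For $n\geq5$, $\ka>0$, $\alpha>0$ and $\beta<1$, we have
\[
(n+2)\min(\ka,\alpha)+2\alpha\leq(n+3)\alpha+\ka\leq(2n-2)\alpha+\ka<1.
\]
Thus the condition on $r$ in \eqref{EQ:qcond} is automatic, and the
corollary follows from Theorem \ref{Th:suff}.

Let further $\alpha<\ka<3\alpha/2$. Then Theorem \ref{Th:suff} only
requires
\[
\frac1q>\frac{n+2}2\alpha,\qquad\frac1{\tq}>\frac12+2\ka-2\alpha,\qquad
\frac1q+\frac1{\tq}=\frac12+(n-1)\alpha+\frac\ka2 .
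\]
Such $q,\tq$ exist if $3\ka<n\alpha$, which is true since $n\geq5$. So the
set of points $(1/r,1/\tr)$ for which \eqref{EQ:main} holds with some
$q,\tq$ has the third point of \eqref{EQ:vertices} in its closure. It
contains the first two by the energy estimate and \eqref{EQ:KT}. It is
symmetric by duality and convex by interpolation. Hence it contains the
interior of $\mathcal P$.
\end{proof}

\section{Sharpness of the estimates}\label{SECTION:sharp}

It remains to prove the following.

\begin{thm}\label{Th:nec}
Suppose $n\geq3$ and $r\geq2$. If estimate \eqref{EQ:local} holds, and in
particular if \eqref{EQ:main} holds, then we have {\rm(C)}.
\end{thm}

Let us first explain the construction. A point source which moves
uniformly with speed $R$ for the time $1/R$ radiates into the unit
neighbourhood of a sphere in the frequency space. The model of Section
\ref{SECTION:canonical} would allow the radiation to stay at full strength
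along radial segments of length $R^{1/2}$, instead of length one. We
achieve this by letting the source jump forward at regular intervals. The
sphere then breaks into teeth which lie on cones with vertex at the
origin. These cones are invariant under dilations, so copies of the source
started at different times all radiate into the same thin set. The
mechanism is that of a blazed diffraction grating. It is also akin to the
train track examples for distance sets of Katz and Tao \cite{KaT}, see
\cite{GIOW}. For the first inequality in (C), an example of the classical
Knapp type would be enough.

\begin{proof}[Proof of Theorem \ref{Th:nec}]
Let $K$ be a large integer, $R=K^2$, and let $c_0>0$ be a small constant.
For an integer $0\leq j<R$, let $X_j$ be the set of points $(s,y)$ such
that
\[
s=\frac jR+\frac k{RK}+\sigma,\qquad
\Big|y-\Big(\frac{2k}K+R\sigma\Big)e_1\Big|\leq\frac{c_0}R,
\]
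for some integer $0\leq k\leq c_0K$ and some $0\leq\sigma\leq c_0/(RK)$.
So the velocity is $Re_1$ with respect to $\sigma$, it is $2Re_1$ with
respect to $k$, and it is zero with respect to $j$. We have
$|X_j|\sim R^{-n-1}$. For an integer $1\leq M\leq R$ and any choice of
signs, the function $F=\sum_{j<M}\pm1_{X_j}$ is supported in
$[0,1]\times\Rn$ and satisfies
\begin{equation}\label{EQ:Fnorm}
\n{F}_{L^{\tq'}L^{\tr'}}\leq C(M/R)^{1/\tq'}R^{-n/\tr'}.
\end{equation}
We set
\begin{gather*}
\Gamma=\{\omega\in{\mathbb S}^{n-1}:\ 1/3\leq\omega_1\leq2/3,\
\dist(K\omega_1^2,2\pi\Z)\leq1/K\},\\
\Omega=\{\rho\omega:\ \omega\in\Gamma,\ |\rho-R\omega_1|\leq K\}.
\end{gather*}
The admissible values of $\omega_1$ form about $K$ intervals of length
about $K^{-2}$. Hence $\Gamma$ has surface measure comparable to $1/K$, and
$|\Omega|\sim R^{n-1}$.

Let $u_j=U(t)\va_{1_{X_j}}$, $t\in J$ and $t_j=t-j/R\in[1,4]$. We claim that
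\begin{equation}\label{EQ:lower}
|u_j(t,x)|\geq cR^{-n-1}\qquad(x\in2t_j\Omega).
\end{equation}
Indeed, let $x=2t_j\xi$ with $\xi=\rho\omega\in\Omega$, and let
$(s,y)\in X_j$. Then $h=s-j/R\leq2c_0/R$, $|y|\leq4c_0$ and $|\xi|\leq R$,
so that
\begin{align*}
\frac{|x-y|^2}{4(t-s)}
&=t_j|\xi|^2+h|\xi|^2-\xi\cdot y+O(c_0)\\
&=t_j|\xi|^2+\sigma(|\xi|^2-R\xi_1)+\frac k{RK}(|\xi|^2-2R\xi_1)+O(c_0).
\end{align*}
The second term in the last line is
$\sigma\rho(\rho-R\omega_1)=O(c_0)$. The third is
\[
\frac k{RK}(\rho-R\omega_1)^2-kK\omega_1^2\in2\pi\Z+O(c_0).
\]
Thus the phase is constant on $X_j$ modulo $2\pi$, up to $O(c_0)$. This
proves \eqref{EQ:lower} if $c_0$ is small.

All the sets $2t_j\Omega$ with $j<M$ are contained in
\[
Z_t=\{\rho\omega:\ \omega\in\Gamma,\ \rho>0,\
|\rho-2tR\omega_1|\leq8K+2M\},
\]
and $|Z_t|\leq CR^{n-1}(1+M/K)$. By \eqref{EQ:lower} and H\"older's
inequality on $Z_t$, we have for every $t\in J$
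\begin{align*}
\Big\|\Big(\sum_{j<M}|u_j(t)|^2\Big)^{1/2}\Big\|_{L^r}
&\geq c|Z_t|^{-\alpha}(MR^{n-1})^{1/2}R^{-n-1}\\
&\geq cM^{1/2}(1+M/K)^{-\alpha}R^{(n-1)/r-n-1}.
\end{align*}
We average \eqref{EQ:local} over the signs, and use Minkowski's and
Khintchine's inequalities. In view of \eqref{EQ:Fnorm} and
$(n-1)/r-n/\tr=\ka+1/r$, we obtain
\[
R^{\ka+1/r}\leq CM^{1/2}(R/M)^{1/\tq}(1+M/K)^{\alpha}.
\]
Taking $M=1$, $M=K$ and $M=R$, and letting $K\to\infty$, we find
\[
\ka+\frac1r\leq\frac1{\tq},\qquad
\ka+\frac1r\leq\frac14+\frac1{2\tq},\qquad
\ka+\frac1r\leq\frac12+\frac\alpha2 .
\]
These are the three inequalities in (C).
\end{proof}

\begin{thebibliography}{GIOW}

\bibitem[BCL]{BCL} N. Bez, J. Cunanan and S. Lee,
{\it Inhomogeneous Strichartz estimates in some critical cases},
Proc. Amer. Math. Soc. {\bf 148} (2020), 639--652.

\bibitem[BD]{BD} J. Bourgain and C. Demeter,
{\it The proof of the $l^2$ decoupling conjecture},
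Ann. of Math. {\bf 182} (2015), 351--389.

\bibitem[CIW]{CIW} A. Carbery, M. Iliopoulou and H. Wang,
{\it Some sharp inequalities of Mizohata--Takeuchi-type},
Rev. Mat. Iberoam. {\bf 40} (2024), 1387--1418.

\bibitem[CW]{CW} T. Cazenave and F. B. Weissler,
{\it Rapidly decaying solutions of the nonlinear Schr\"odinger equation},
Comm. Math. Phys. {\bf 147} (1992), 75--100.

\bibitem[F]{F} D. Foschi,
{\it Inhomogeneous Strichartz estimates},
J. Hyperbolic Differ. Equ. {\bf 2} (2005), 1--24.

\bibitem[GIOW]{GIOW} L. Guth, A. Iosevich, Y. Ou and H. Wang,
{\it On Falconer's distance set problem in the plane},
Invent. Math. {\bf 219} (2020), 779--830.

\bibitem[Ka]{Ka} T. Kato,
{\it An $L^{q,r}$-theory for nonlinear Schr\"odinger equations},
Adv. Stud. Pure Math. {\bf 23} (1994), 223--238.

\bibitem[KaT]{KaT} N. H. Katz and T. Tao,
{\it Some connections between Falconer's distance set conjecture and sets
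of Furstenburg type}, New York J. Math. {\bf 7} (2001), 149--187.

\bibitem[KT]{KT} M. Keel and T. Tao,
{\it Endpoint Strichartz estimates},
Amer. J. Math. {\bf 120} (1998), 955--980.

\bibitem[Ko]{Ko} Y. Koh,
{\it Improved inhomogeneous Strichartz estimates for the Schr\"odinger
equation}, J. Math. Anal. Appl. {\bf 373} (2011), 147--160.

\bibitem[KS]{KS} Y. Koh and I. Seo,
{\it Inhomogeneous Strichartz estimates for Schr\"odinger's equation},
J. Math. Anal. Appl. {\bf 442} (2016), 715--725.

\bibitem[RS]{RS} M. Ruzhansky and M. Sugimoto,
{\it Smoothing properties of evolution equations via canonical transforms
and comparison}, arXiv preprint (2006);
Proc. London Math. Soc. {\bf 105} (2012), 393--423.

\bibitem[Sc]{Sc} R. Schippa,
{\it Generalized inhomogeneous Strichartz estimates},
Discrete Contin. Dyn. Syst. {\bf 37} (2017), 3387--3410.

\bibitem[St]{St} R. S. Strichartz,
{\it Restrictions of Fourier transforms to quadratic surfaces and decay of
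solutions of wave equations}, Duke Math. J. {\bf 44} (1977), 705--714.

\bibitem[T]{T} T. Tao,
{\it A sharp bilinear restriction estimate for paraboloids},
Geom. Funct. Anal. {\bf 13} (2003), 1359--1384.

\bibitem[TVV]{TVV} T. Tao, A. Vargas and L. Vega,
{\it A bilinear approach to the restriction and Kakeya conjectures},
J. Amer. Math. Soc. {\bf 11} (1998), 967--1000.

\bibitem[V]{V} M. C. Vilela,
{\it Inhomogeneous Strichartz estimates for the Schr\"odinger equation},
Trans. Amer. Math. Soc. {\bf 359} (2007), 2123--2136.

\bibitem[WW]{WW} H. Wang and S. Wu,
{\it Restriction estimates using decoupling theorems and two-ends
Furstenberg inequalities}, arXiv:2411.08871.

\end{thebibliography}

\end{document}
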